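\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\title[Surface group epimorphisms onto $\PSL(\F_q)$]{Mapping class group orbits of surface group epimorphisms onto $\PSL(\F_q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be any power of a prime $p\geq 17$. We show that in every genus $g\geq 3$ the epimorphisms from a closed surface group onto $\PSL(\F_q)$ form exactly two mapping class group orbits, and that those onto $\SL(\F_q)$ form one. For these groups, this answers Lubotzky's question on the surface analogue of Wiegold's conjecture. The bound on the genus is sharp. We also prove that every representation of a closed surface group of genus at least two into $\PSL(\overline{\F}_p)$ kills an essential simple closed curve.
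\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geq 2$ and let $\pi=\pi_1(\Sigma)$. The group $\Aut^+(\pi)$ of orientation-preserving automorphisms is the mapping class group of $\Sigma$ with a base point. It acts on the homomorphisms from $\pi$ to any group.

\begin{definition}
Two homomorphisms defined on $\pi$ are \emph{equivalent} if they lie in the same $\Aut^+(\pi)$-orbit. A \emph{splitting} of a homomorphism $\rho$ is a standard generating set $a_1,b_1,\dots,a_g,b_g$ such that all the groups $\langle\rho(a_i),\rho(b_i)\rangle$ are abelian. These groups are the \emph{factors} of the splitting.
\end{definition}

Let $G$ be a non-abelian finite simple group. Dunfield and Thurston \cite[Theorem 1.3]{DT06} proved that, when $g$ is large enough in terms of $G$, epimorphisms $\pi\to G$ are classified up to equivalence and automorphisms of $G$ by the image of the fundamental class in $H_2(G,\Z)/\mathrm{Out}(G)$. Lubotzky \cite{Lu11} asked whether this holds as soon as $g\geq 3$, in analogy with Wiegold's conjecture for free groups. Funar and Lochak \cite{FL18} showed that it fails for certain groups that come from quantum representations. We prove it for $\PSL(\F_q)$ in characteristic at least $17$. Here $H_2(G,\Z)=\Z/2$, and the invariant is the obstruction to lifting to $\SL(\F_q)$.

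\begin{theorem}\label{thm:main}
Let $q$ be a power of a prime $p\geq17$ and let $g\geq3$. The epimorphisms $\pi\to\PSL(\F_q)$ form exactly two equivalence classes: those that lift to $\SL(\F_q)$ and those that do not. All epimorphisms $\pi\to\SL(\F_q)$ are equivalent.
\end{theorem}

In particular, the moduli space of connected unramified $\SL(\F_q)$-covers of complex curves of genus $g\geq 3$ is connected. The theorem is false for $g=2$, see Remark \ref{rem:two}. Its main ingredient does hold in genus two.

\begin{theorem}\label{thm:split}
Let $p\geq17$ and $g\geq2$. Every homomorphism $\rho\colon\pi\to\PSL(\overline{\F}_p)$ has a splitting. If $\rho$ is irreducible and lifts to $\SL(\overline{\F}_p)$, all factors can be chosen cyclic, so that $\rho$ extends over a handlebody. If $\rho$ is irreducible and does not lift, one factor can be chosen to be a Klein four-group and the others cyclic.
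\end{theorem}

For general finite groups there may be no essential simple closed curve in the kernel \cite{Li00}. We do not treat the characteristics $p\leq13$.

To our knowledge, Lubotzky's question had not been answered positively for any infinite family of simple groups. The analogue for free groups is due to Gilman \cite{Gi77} for $\PSL(\F_p)$ in rank at least three, and to Garion \cite{Ga08} for $\PSL(\F_q)$ in rank at least four. For surfaces, the closest results concern the one-holed torus and the four-holed sphere over prime fields. Following Bourgain, Gamburd and Sarnak \cite{BGS26} and Chen \cite{Ch24}, the orbits of generating pairs of $\SL(\F_p)$ were classified for large $p$ by Kingsbury-Neuschotz \cite{KN26} and Chen \cite{Ch26}, with an explicit bound by Jiang \cite{Ji26}. Martin \cite{Ma25} classified them for $p$ outside certain congruence classes. We do not use these classifications. We need a weaker statement on the one-holed torus, Proposition \ref{prop:zero}, but we need it over all finite fields of characteristic $p$.

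The proof has two parts. In Section \ref{sec:reduction} we assume Proposition \ref{prop:zero}, which finds in a handle a simple closed curve that is sent to an involution. We cut along such curves until we reach a four-holed sphere with dihedral image, and there we find a curve in the kernel. As in the work of Gallo, Kapovich and Marden \cite{GKM00}, the cutting starts with the search for a suitable handle. Once $\rho$ is split, we conclude with arguments in the style of Gilman and Evans \cite{Ev93}.

In Section \ref{sec:torus} we prove Proposition \ref{prop:zero}. The idea of studying sums of polynomials over an orbit, modulo $p$, is Martin's \cite{Ma25}. We collect these sums in a series that satisfies the recursion of Bowditch's proof of McShane's identity \cite{Bo96}. We then constrain them with the Galois action on covers of a nodal cubic, which is given by Jacobi sums. Galois actions at such degenerations go back to Ihara and Nakamura \cite{IN97}, and Chen \cite{Ch26} uses the same covers through their stable reduction at $p$.

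\section{Reduction to the one-holed torus}\label{sec:reduction}

Throughout the paper $p\geq17$ and $\F=\overline{\F}_p$. For $A,B$ in $\SL(\F)$ or $\PSL(\F)$ we put $\kappa(A,B)=\tr(ABA^{-1}B^{-1})+2$, computed with any lifts. The pair is reducible exactly when $\kappa=4$. We call it \emph{good} if $\kappa\neq0,4$. In this section we deduce both theorems from Proposition \ref{prop:zero}, which says that a good pair sends some primitive element of the free group of rank two to an involution of $\PSL(\F)$.

\subsection{Mapping class group action}

Let $S$ be a compact connected oriented surface. A \emph{curve} is an essential non-peripheral simple closed curve. A \emph{standard system} for $\pi_1(S)$ is one of the usual generating sets, made of pairs $(a_i,b_i)$ and boundary loops $r_j$. The relator is the product of the \emph{blocks} $[a_i,b_i]=a_ib_ia_i^{-1}b_i^{-1}$ and $r_j$, which we allow in any order. A \emph{handle} is a pair $(a,b)$ in a standard system.

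The following substitutions preserve the relator and the set of peripheral classes. By the Dehn--Nielsen--Baer theorem \cite[Chapter 8]{FM12}, they produce new standard systems.
\begin{enumerate}
\item[(S1)] Replace a handle $(a,b)$ by $(ab,b)$ or by $(a,ba)$.
\item[(S2)] Exchange two consecutive blocks, conjugating one of them by the other.
\item[(S3)] If the product of the first few blocks is $c$, conjugate all later generators by a power of $c$.
\item[(S4)] If $[a,b]$ is followed by the letter $d$, replace $(b,d)$ by $(d^{-1}b,hdh^{-1})$, where $h=[a,d^{-1}b]^{-1}a$. If $d$ begins a handle $(d,b')$, also replace $b'$ by $b'h^{-1}$.
\item[(S5)] If $[a,b]$ is followed by $[a',b']$, replace $(b,a',b')$ by $(eb,ea'e^{-1},b'e^{-1})$, where $e=ba^{-1}b^{-1}a'$.
\end{enumerate}
We may also permute the blocks cyclically.

Conjugacy classes of primitive elements of $\langle a,b\rangle$ correspond to primitive vectors of $\Z^2$. So (S1) and its inverses put any primitive element in first position, up to conjugacy. By Euclid's algorithm, every homomorphism from $\langle a,b\rangle$ to a cyclic group kills a primitive element.

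\begin{lemma}\label{lem:moves}
Consider a splitting of a homomorphism from $\pi$ to a finite group. Its handles can be permuted without changing their values. A handle with cyclic image can be given the values $(1,x)$, for any generator $x$ of that image. The element $x$ can then be multiplied, on either side, by any element of the group generated by the other factors, without changing the other values.
\end{lemma}

\begin{proof}
The first two claims follow from (S2) and (S1). If the next handle has values $(\alpha,\beta)$, then (S4) replaces $x$ by $\alpha^{-1}x$ and changes no other value. Using (S1) on that handle, we can also multiply by $(\alpha\beta)^{-1}$. This gives all left multiplications. Inverting $x$ gives the right ones.
\end{proof}

\subsection{Curves in the kernel}

Write $\ell(M)$ for the lower left entry of a matrix $M$, so that $M$ fixes $\infty\in\PP^1(\F)$ when $\ell(M)=0$. Put $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $U^t=I+tE$ and $U=U^1$. We have $\tr(ME)=\ell(M)$ and $\tr(MEM'E)=\ell(M)\ell(M')$. If $D\in\SL(\F)$ does not commute with $U$, then
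\begin{equation}\label{eq:lead}
D_t:=U^tDU^{-t}=e\,t^jE+(\text{lower powers of }t),\qquad e\neq0,\quad j\in\{1,2\},
\end{equation}
and $D_t^{-1}=(\tr D)I-D_t$ has leading term $-e\,t^jE$. Capital letters denote lifts to $\SL(\F)$ of the images of the corresponding loops.

\subsubsection{Positive genus case}

\begin{lemma}\label{lem:handle}
Let $S$ have genus at least two, or genus one and at least two boundary components. Let $\rho\colon\pi_1(S)\to\PSL(\F)$ be irreducible and send all boundary loops to involutions. Then some handle is good, or has cyclic image, or has a Klein four-group as image.
\end{lemma}

\begin{proof}
Suppose not, so that every handle has $\kappa\in\{0,4\}$. Given a handle $(a,b)$, the moves (S1) and (S2) let us choose the next letter $d$ among all the remaining $a_i$, $a_ib_i$ and $r_j$. These elements generate the fundamental group of the complement of the handle.

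Assume that $(a,b)$ has $\kappa=0$. Its image is not a Klein four-group, so $[A,B]\neq-I$, and $\tr A,\tr B,\tr AB$ are not all zero. After (S1) and a conjugation we have $\tr A\neq0$ and $[A,B]=-U$. Put $A'=BA^{-1}B^{-1}=-A^{-1}U$. From $\tr A'=\tr A$ we get $\ell(A')=\ell(A)=2\tr A\neq0$. By (S3) and (S4), the pair $(A,D_t^{-1}B)$ comes from a handle for each $t\in\F_p$. Hence
\[\tr[A,D_t^{-1}B]=\tr(AD_t^{-1}A'D_t)\]
takes only the values $\pm2$ on $\F_p$. This polynomial has degree at most $4$, so it is constant. If $D$ did not commute with $U$, its coefficient of $t^{2j}$ would be $-e^2\ell(A)^2\neq0$ by \eqref{eq:lead}. So the image of the complement of the handle is an abelian $p$-group. This forces $S$ to be closed and $\rho([a,b])=1$, a contradiction.

Thus every handle is reducible. Euclid's algorithm, applied to the eigenvalues on a common eigenvector, gives a handle with $\rho(a)$ unipotent. Its image is not cyclic, so $\rho(a)$ has a single fixed point. The handles $(a,b)$ and $(a,d^{-1}b)$ are reducible, so $\rho(b)$ and all the $\rho(d)$ fix this point. This contradicts irreducibility.
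\end{proof}

\subsubsection{Planar case}

\begin{lemma}\label{lem:planar}
Let $S$ be a sphere with $n\geq4$ holes, and let $\rho\colon\pi_1(S)\to\PSL(\F)$ send all boundary loops to involutions. Assume that $\rho(r_2r_3)$ is not unipotent for some standard system. Then $\rho$ kills a curve.
\end{lemma}

\begin{proof}
For any standard system put $X=R_1R_2$, $Y=R_2R_3$ and $\tau=\tr R_1R_2R_3$. Since $R_i^2=-I$, we have $[X,Y]=-(R_1R_3R_2)^2$ and $\tr R_1R_3R_2=-\tau$. So $\kappa(X,Y)=4-\tau^2$. Up to sign, the moves (S2) on $r_1,r_2,r_3$ act by
\begin{equation}\label{eq:braid}
(X,Y)\mapsto(X,XY)\quad\text{and}\quad(X,Y)\mapsto(XY^{-1},Y).
\end{equation}
They can therefore make $\rho(r_1r_2)$ conjugate to any primitive word in $X,Y$.

Suppose that no curve is killed, and consider the given system. If $\tau=0$, then $X$ and $Y$ commute. They lie in a torus, so they generate a cyclic group, and a primitive word is trivial. Hence $\tau\neq0$. This settles the case $n=4$, where $\tau=\pm\tr R_4=0$.

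Let $n\geq5$ and argue by induction. If some standard system has $\tau\neq0,\pm2$, Proposition \ref{prop:zero} lets us assume that $\rho(r_1r_2)$ is an involution. Cut off the pair of pants that this curve bounds. The remaining sphere has consecutive boundary loops $r_1r_2$ and $r_3$, whose product has trace $\pm\tau$. The induction hypothesis then gives a curve in the kernel.

So $\tau\in\{0,\pm2\}$ for all standard systems, and for the given one we may assume $R_1Y=\pm U$. For $j\geq4$, move $r_j$ to the fourth place and apply (S3). We find that $\tr(YU^tR_jU^{-t})\in\{0,\pm2\}$ for $t\in\F_p$, so this polynomial is constant. Neither $R_j$ nor $Y$ commutes with $U$. Applying \eqref{eq:lead} to each of them gives $\ell(Y)=\ell(R_j)=0$. Then $\ell(R_1)=0$ too. Also $\ell(R_3)\neq0$, because two involutions with a common fixed point have a unipotent product.

With indices modulo $n$, we now have $R_4R_5=\pm U^\alpha$ and $R_5R_6=\pm U^\beta$, where $\beta\neq0$. Iterating (S2) on $r_5,r_6$ replaces $\alpha$ by $\alpha-t\beta$. Then $\tr R_3R_4R_5=\pm(\alpha-t\beta)\ell(R_3)$ cannot stay in $\{0,\pm2\}$, a contradiction.
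\end{proof}

\subsubsection{Closed case}

We use the following remark several times. If $\rho$ kills a separating curve of $\Sigma$, it defines a representation of each side capped off by a disc. Any mapping class of such a capped surface can be made the identity on the disc, and so extends to $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm:split}]
We first show that $\rho$ kills a curve. If $\rho$ is reducible, its diagonal character has cyclic image, so it is trivial on some handle. That handle has abelian image, and its boundary is killed.

If $\rho$ is irreducible, apply Lemma \ref{lem:handle}. A handle with abelian image finishes the argument. In a good handle we may assume that $\rho(a)$ is an involution, and we cut along $a$. The new boundary loops $a$ and $ba^{-1}b^{-1}$ map to involutions whose product is not unipotent. So the cut surface is still irreducible, and we can repeat. After $g$ cuts, Lemma \ref{lem:planar} applies.

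If a nonseparating curve is killed, so is the boundary of a handle containing it. A splitting is now obtained by induction on $g$. Each factor is cyclic, a Klein four-group, or a unipotent group $(\Z/p)^2$, which we call a \emph{plane}.

Let $\rho$ be irreducible, and suppose that a handle $(a,b)$ maps onto a plane fixing $\infty$. We may assume that in the next handle $(a',b')$ we have $\ell(A')\neq0$. We work in the closed genus two surface that these handles define. If $A=U^\alpha$, the handle $(a,a'^{-1}b)$ has $\kappa=4+\alpha^2\ell(A')^2$. By (S1) there are $p^2-1$ choices for $\alpha$, so we can make it good. This gives a nonseparating curve $c_1$ sent to an involution, with irreducible complement. Apply Lemma \ref{lem:handle} to this complement.
\begin{itemize}
\item If we get a handle with cyclic or Klein image, it is part of a splitting whose other factor contains an involution.
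\item Otherwise we get a second such curve $c_2$. By Lemma \ref{lem:planar}, a curve $c$ disjoint from $c_1\cup c_2$ is killed. If $c$ separates, both factors contain an involution. If not, one factor is cyclic and the other contains a conjugate of $\rho(c_1)$.
\end{itemize}
In all cases neither new factor is a plane. So we can remove all planes.

Next let two consecutive handles have Klein images, with values $(\alpha,\beta)$ and $(\alpha',\beta')$. Let $m$ be the order of $\alpha\alpha'$. If $m$ is even, put $\zeta=(\alpha\alpha')^{m/2}$. Applying (S5) $m/2$ times gives the commuting pairs $(\alpha,\zeta\beta)$ and $(\alpha',\beta'\zeta)$. Both $\zeta$ and $\beta$ exchange the two fixed points of $\alpha$, so $\langle\alpha,\zeta\beta\rangle$ is cyclic.

If $m$ is odd, cut the genus two surface along $a$ and $a'$. In \eqref{eq:braid}, the matrices $X$ and $Y$ then project to $1$ and $\alpha\alpha'$. Applying the second move $m$ times gives a killed curve homologous to $a+a'$, hence nonseparating. Again one factor becomes cyclic and the other contains an involution.

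So we may assume that at most one factor is not cyclic. The commutator of lifts is $I$ for a cyclic factor and $-I$ for a Klein factor, and $\rho$ lifts exactly when the product of these commutators is $I$.
\end{proof}

\subsection{Split epimorphisms}

Let $G=\PSL(\F_q)$ and $g\geq3$. By Dickson's theorem \cite[Chapter 3, \S6]{Su82}, a finite subgroup of $\PSL(\F)$ fixes a point of $\PP^1(\F)$, or is dihedral, or is isomorphic to $A_4$, $S_4$ or $A_5$, or is conjugate to $\PSL(\F_{q_0})$ or $\PGL(\F_{q_0})$ for a power $q_0$ of $p$. In the last case we call it \emph{large, of level $q_0$}.

Fix an epimorphism $\pi\to G$ and a splitting as in Theorem \ref{thm:split}. An \emph{entry} is an element $x$ such that a handle has values $(1,x)$ after some moves of Lemma \ref{lem:moves}. We first make two factors generate a large group, and then raise its level.

\begin{lemma}\label{lem:coset}
Let $H<G$ be isomorphic to $A_4$, $S_4$ or $A_5$, and let $\nu=3$, $4$ or $5$ respectively. If $y\notin H$, then $Hy$ contains an element of order greater than $\nu$.
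\end{lemma}

\begin{proof}
Put $T=\tr^2$. Let $f$ be $T(T-1)$, $T(T-1)(T-2)$ or $T(T-1)(T-2)(T^2-3T+1)$ respectively. It vanishes on elements of order $2,\dots,\nu$, and not on the identity. It is a linear combination of the characters of binary forms of even degree at most $2\deg_Tf$. The first non-constant invariant forms of $H$ have degree $6$, $8$ and $12$, as in characteristic zero, since $p\nmid|H|$. So $\sum_{h\in H}f(hy)$ does not depend on $y$, and it is nonzero for $y=1$.
\end{proof}

\begin{lemma}\label{lem:start}
After moves of Lemma \ref{lem:moves}, two factors generate a large subgroup, and one of them is the Klein factor if there is one.
\end{lemma}

\begin{proof}
Suppose that this cannot be achieved.

\emph{All factors are cyclic.} Let $x$ be an entry of maximal order $\nu$, and work in a splitting where it occurs. Assume $\nu>5$. If $x$ is unipotent, all the other entries fix its fixed point, which is absurd. Otherwise diagonalize $x$. Each other entry is then upper triangular, lower triangular or antidiagonal. Since they generate $G$ with $x$, two of them are non-diagonal and of different types. Their product is an entry of none of the three types, a contradiction.

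Assume $\nu\leq5$. Some other entry $y$ does not normalize $\langle x\rangle$. Put $H=\langle x,y\rangle$. If $H$ fixes a point, it contains a nontrivial unipotent $u$, and a third entry $y'$ moves that point. The entries $u^ty'$ then have lifts with $p$ different traces, whereas elements of order at most $5$ give only $11$. If $H$ is dihedral, then $\nu=2$. So $x$, $y$ and $xy$ have order at most $2$, and $H$ is abelian, which it is not. Thus $H=A_5$ if $\nu=5$, $H=S_4$ if $\nu=4$, and $H\supset A_4$ otherwise. Lemma \ref{lem:coset}, applied to an entry outside $H$, contradicts the maximality of $\nu$.

\emph{There is a Klein factor $V$.} For each entry $y$, the group $\langle V,y\rangle$ is dihedral, $A_4$, $S_4$ or $A_5$. It follows that
\begin{equation}\label{eq:inv}
y\text{ normalizes }V,\text{ or }Vy\text{ contains an involution.}
\end{equation}
Indeed, in a dihedral group each coset of $V$ contains a reflection. In $S_4$ a non-normal $V$ is the stabilizer of a pair, and any two pairs are exchanged by an involution. In $A_5$ the twelve involutions outside $V$ lie in distinct cosets, which are the twelve cosets outside its normalizer.

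Suppose that $H=\langle V,x\rangle$ is dihedral of order at least $12$ for some entry $x$. Let $\alpha\in V$ be its central involution. Another entry $y$ does not commute with $\alpha$, and all elements of $Hy$ are entries. Two involutions of $Hy$ cannot differ by a nontrivial rotation of $H$, since they would invert it and so commute with $\alpha$. Hence $Hy$ contains at most two involutions. It consists of at least three cosets of $V$, so by \eqref{eq:inv} we may assume that $y$ normalizes $V$. An involution in $Hy$ exchanges $\alpha$ and $y^{-1}\alpha y\in V$ under conjugation, so it normalizes $V$ too. Now \eqref{eq:inv} shows that all of $H$ normalizes $V$, which is false.

So all entries have order at most $5$. By Lemma \ref{lem:coset}, no $\langle V,x\rangle$ is $A_5$. Then all entries have order at most $4$, and by the same lemma no $\langle V,x\rangle$ is $S_4$. All entries therefore normalize $V$, which is absurd.
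\end{proof}

\begin{lemma}\label{lem:redundant}
After moves of Lemma \ref{lem:moves}, there is a cyclic factor such that the other factors generate $G$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:start}, there is an entry $x$ such that the other factors generate a large group $H$. Choose the splitting and $x$ so that the level $q_0=p^{f}$ of $H$ is maximal, and suppose $q_0<q$. After conjugation, $\PSL(\F_{q_0})\subset H\subset\PGL(\F_{q_0})$ and $x\notin\PGL(\F_{q_0})$. Take $\gamma\neq1$ in one of the other factors, in the Klein factor if there is one. Lift $x$ and $\gamma$ to $\SL(\F)$.

The $\F_{q_0}$-linear map $h\mapsto\tr(hx)$ from $M_2(\F_{q_0})$ to $\F$ has rank at least two. The quadric $\det h=1$ contains no affine plane. So the map takes each value at most $2q_0$ times on $\SL(\F_{q_0})$. The same holds for $x\gamma$. We discard the following elements $h\in\SL(\F_{q_0})$.
\begin{itemize}
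\item Those for which $hx$ has order at most $5$ in $G$, or $\tr^2(hx)$ has degree at most $f$ over $\F_p$. This involves at most $2q_0$ values of $\tr^2$, hence at most $8q_0^2$ elements.
\item Those for which $hx$ and $\gamma$ share a fixed point. There are at most $2q_0^2$.
\item Those for which $\tr(hx\gamma)=0$. There are at most $2q_0$.
\end{itemize}
Since $q_0^3-q_0>11q_0^2$, some $h$ remains. By Dickson's theorem, $\langle\gamma,hx\rangle$ is large of level greater than $q_0$. Replacing $x$ by $hx$ and omitting a third factor contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For any nontrivial $u,v\in G$ there is $z$ with $\langle u,z\rangle=\langle v,z\rangle=G$ \cite{BGK08}. By Lemmas \ref{lem:redundant} and \ref{lem:moves}, one entry can be given any value.

In the liftable case we follow Evans \cite{Ev93}. Fix generators $y_1,y_2$ of $G$. Let the entries be $x_1,\dots,x_g$, with $x_1\neq1$ and $x_g$ free. Set $x_g=z$, where $\langle x_1,z\rangle=\langle y_2,z\rangle=G$. We can then set $x_2=y_2$, next $x_1=y_1$, and finally $x_3=\dots=x_g=1$.

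In the other case, fix generators $\alpha,\beta_0$ of a Klein four-group and an element $z$ with $\langle\alpha,z\rangle=G$. All involutions of $G$ are conjugate. So, after an inner automorphism of $\pi$, the Klein handle has values $(\alpha,\beta)$. Set the free entry equal to $z$, which frees a second one. The element $r=\beta_0\beta$ lies in the torus containing $\alpha$. Give the second free handle the values $(\alpha r,1)$, place it after the Klein handle, and apply (S5). We get $(\alpha,\beta_0)$ and a handle with cyclic image. Now set all entries other than $z$ equal to $1$. Both normal forms are epimorphisms, so there are exactly two classes.

Finally consider an epimorphism onto $\SL(\F_q)$, and put its projection in normal form. Fix lifts $Y_1,Y_2$ of $y_1,y_2$. Each handle has cyclic image, so we may take the entries to be $\pm Y_1,\pm Y_2,\pm I,\dots,\pm I$. The first two generate $\SL(\F_q)$. Set the third equal to $-I$, use it to correct the first two signs, and then clear the remaining entries.
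\end{proof}

\begin{remark}\label{rem:two}
In genus two the hyperelliptic involution $\iota$ is central in the mapping class group. So whether $\rho\circ\iota$ is $G$-conjugate to $\rho$ is an invariant of $\rho$. If $\rho$ has values $(1,A,1,B)$, then $\iota$ inverts $A$ and $B$ up to conjugacy. This inversion is conjugation by $AB-BA$, whose determinant is $2-\tr[A,B]$. Take $A=\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda$ generating $\F_q^\times$, and $B=\left(\begin{smallmatrix}1&1\\c&1+c\end{smallmatrix}\right)$ with $c\neq0$. They generate $G$, and the determinant is $c(\lambda-\lambda^{-1})^2$. Square and non-square values of $c$ therefore give inequivalent liftable epimorphisms.
\end{remark}

\section{Involutions in the one-holed torus}\label{sec:torus}

The traces $(x,y,z)=(\tr B,\tr AB,\tr A)$ of a pair with $\kappa(A,B)=k$ lie on the surface
\[\mathcal X_k\colon\quad x^2+y^2+z^2-xyz=k.\]
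For $k\neq4$, the points of $\mathcal X_k(\F)$ correspond to the conjugacy classes of such pairs in $\SL(\F)$. Let $\Gamma$ be the group generated by the permutations of coordinates, the involution $z\mapsto xy-z$ and the changes of two signs. Up to sign, the coordinates along a $\Gamma$-orbit are the traces of the primitive words in $A,B$. It remains to prove the following.

\begin{proposition}\label{prop:zero}
Let $p\geq17$ and $k\in\F\setminus\{0,4\}$. Every $\Gamma$-orbit in $\mathcal X_k(\F)$ contains a point with a zero coordinate.
\end{proposition}

Suppose that some orbit has no zero coordinate. Let $G_0<\PSL(\F)$ be the finite group generated by one of its pairs. Let $O\subset\mathcal X_k(\F)$ be the union of all the orbits without zero coordinate whose pairs generate a conjugate of $G_0$. This set is finite and nonempty. We write $k-2=\mu+\mu^{-1}$, so that $\mu\neq\pm1$.

\subsection{A generating series}

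We parametrize a generic point $(X,Y,Z)$ of $\mathcal X_k$ by
\begin{equation}\label{eq:param}
Z=\lambda+\lambda^{-1},\qquad w=\frac{Z^2-k}{Z^2-4},\qquad X=\xi+\frac w\xi,\qquad Y=\lambda\xi+\frac{w}{\lambda\xi}.
\end{equation}
Define polynomials by $D_M(a+b,ab)=a^M+b^M$ for $M>0$ and $D_0=1$. Put
\[f_M(\lambda)=(\lambda-\lambda^{-1})\sum_{(x,y,z)\in O}\frac{D_M(x,w)}{Z-z},\qquad S_M(\lambda)=\sum_{\substack{(x,y,z)\in O\\ z=\lambda+\lambda^{-1}}}D_M(x,w).\]
At $\lambda\neq0,\pm1$ the rational function $f_M$ has at most a simple pole, with residue $\lambda S_M(\lambda)$. Our hypothesis on $O$ implies that $f_M$ is regular at $\lambda^2=-1$, where $w=k/4$.

Let $\psi=\sum_{m\geq n}\psi_mX^{-m}$ be an even series with $n\geq2$. Regard $Y^{-1}=X^{-1}Z^{-1}(1+\cdots)$ as a series in $X^{-1},Z^{-1}$. There is a unique series $\Theta_\psi$, even in each variable and divisible by $X^{-2}Z^{-2}$, such that
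\begin{equation}\label{eq:rec}
\Theta_\psi(X,Z)=2\psi(Y)+\Theta_\psi(X,Y)+\Theta_\psi(Y,Z).
\end{equation}
Indeed, both substitutions on the right raise the total degree. Moreover $\Theta_\psi(X,Z)-2\psi(Y)$ has only terms of total degree at least $3n$.

Let $L_M(\psi)$ be the coefficient of $\xi^{-M}$ in $\psi(X)+\psi(Y)+\Theta_\psi(X,Y)$. It is a linear form in $\psi_2,\dots,\psi_M$ with coefficients in $\Z[\frac12,k,w,\lambda^{\pm1}]$. Over $(X,Y)$, the role of $Y$ in \eqref{eq:rec} is played by
\[XY-Z=\lambda\xi^2+(w-1)Z+w^2\lambda^{-1}\xi^{-2}.\]
Hence, for $M<3n$,
\begin{equation}\label{eq:L}
L_M(\psi)=(1+\lambda^{-M})Q_M(w)+2\,[\xi^{-M}]\,\psi(XY-Z),
\end{equation}
where the last term vanishes for $M<2n$, and where
\[Q_M(w)=[\xi^{-M}]\,\psi(\xi+w/\xi)=\sum_{j\geq0}\binom{2j-M}{j}\psi_{M-2j}\,w^j.\]
The first of these polynomials are
\begin{equation}\label{eq:Q}
\begin{gathered}
Q_n=\psi_n,\qquad Q_{n+2}=\psi_{n+2}-n\psi_nw,\\
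Q_{n+4}=\psi_{n+4}-(n+2)\psi_{n+2}w+\tfrac12n(n+1)\psi_nw^2.
\end{gathered}
\end{equation}

Put $c_m=\sum_OD_m(z,1)$, and define the even series $\varphi$ by $\varphi(Z)=\sum_{m>0}c_m\lambda^{-m}$.

\begin{lemma}\label{lem:series}
We have $\varphi\neq0$, and $(1-\lambda^{-M})f_M=L_M(\varphi)$ for all $M>0$.
\end{lemma}

\begin{proof}
Let $R(X,Y)=\sum_O(X-x)^{-1}(Y-y)^{-1}$. It is symmetric and odd in each variable. It is nonzero, since each pair $(x,y)$ that occurs does so once or twice. For two points of $\mathcal X_k$, expanding the difference of their equations gives
\[\sum_{\mathrm{cyclic}}\frac{(2z-xy)+(2Z-XY)}{(X-x)(Y-y)}=-1.\]
Sum this over $O$. The terms in $2z-xy$ cancel under $z\mapsto xy-z$, and so do their cyclic analogues. We obtain
\begin{equation}\label{eq:three}
(XY-2Z)R(X,Y)+(YZ-2X)R(Y,Z)-(2Y-XZ)R(X,Z)=|O|.
\end{equation}
Consider the symmetric series
\[\Psi(X,Y)=XY\,R(X,Y)\sqrt{1-4X^{-2}-4Y^{-2}+4kX^{-2}Y^{-2}}\in\F[[X^{-2},Y^{-2}]],\]
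whose constant term is $|O|$. Expanded in $\lambda^{-1}$ and $\xi^{-1}$, the three products in \eqref{eq:three} are $\Psi(X,Y)$, $\Psi(Y,Z)$ and $\Psi(X,Z)$. We have
\[2Y-XZ=(\lambda-\lambda^{-1})\Big(\xi-\frac w\xi\Big),\qquad\frac{\xi-w/\xi}{X-x}=\sum_{M\geq0}D_M(x,w)\xi^{-M}.\]
So $\Psi(X,Z)=\sum f_M\xi^{-M}$, and likewise $\Psi(Y,Z)=\sum f_M(\lambda\xi)^{-M}$. Also $f_0=|O|+\varphi(Z)$.

It follows that $\Psi(X,Z)=|O|+\varphi(X)+\varphi(Z)+\Theta(X,Z)$, with $\Theta$ divisible by $X^{-2}Z^{-2}$. Equation \eqref{eq:three} becomes \eqref{eq:rec}, so $\Theta=\Theta_\varphi$. Its coefficient of $\xi^{-M}$ is the stated identity.

If $\varphi=0$, then $(2Y-XZ)R(X,Z)$ is constant. This function changes sign under $Y\mapsto XZ-Y$, so $R=0$, a contradiction.
\end{proof}

Taking residues at $\lambda\neq\pm1$, we see that $S_M(\lambda)=0$ if $\lambda^M\neq1$, and that
\begin{equation}\label{eq:res}
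M\,S_M(\lambda)=L_M(\varphi)\qquad\text{if }\lambda^M=1.
\end{equation}

Formula \eqref{eq:L} says little about a series of order two. We remove that term with a series that does not contribute to \eqref{eq:res}. It is a form of the gap function in McShane's identity for a torus with boundary \cite{TWZ08}.

\begin{lemma}\label{lem:gap}
Define $\varphi^*$, with coefficients in $\Q[k]$, by
\[\varphi^*(Z)=\sum_{j\geq1}\frac1j\,\frac{\mu^j-\mu^{-j}}{\mu-\mu^{-1}}\,\lambda^{-2j}.\]
Then $L_M(\varphi^*)$ vanishes at every complex $M$-th root of unity $\lambda\neq\pm1$.
\end{lemma}

\begin{proof}
The claim is polynomial in $k$, so take $k=4\cos^2\theta$ with $0<\theta<\pi/2$. The compact component of $\mathcal X_k(\mathbb R)$ is given by
\[z=2\cos\vartheta,\qquad x=2\sqrt{w(z)}\cos\eta,\qquad y=2\sqrt{w(z)}\cos(\eta+\vartheta),\]
with $\theta\leq\vartheta\leq\pi-\theta$. The measure $d\vartheta\,d\eta=|dx\,dz/(2y-xz)|$ is $\Gamma$-invariant. So the identity of Lemma \ref{lem:series} holds with integrals in place of sums. For even $m$, the integral $c_m$ is proportional to $\sin(m\theta)/m$. The associated series is therefore a nonzero multiple of $\varphi^*$.

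The mean of $D_M(x,w(Z))$ over $\eta$ is a polynomial in $w(z)$ and $w(Z)$ that vanishes when they are equal. So $f_M$ extends holomorphically to all $\lambda\neq0,\pm1$, and the claim follows.
\end{proof}

The terms of $\varphi^*$ of degree less than $2p$ are $p$-integral. Let $\overline{\varphi}^*$ be the reduction of their sum. From now on we put
\[\psi=\varphi-c_2\,\overline{\varphi}^*,\]
and we let $n\geq4$ be its order. By Lemma \ref{lem:gap}, formula \eqref{eq:res} holds with $\psi$ in place of $\varphi$ for even $M<2p$. If $c_2=0$, it holds for all $M$.

\begin{lemma}\label{lem:order}
If $c_2\neq0$, then $n\leq p+1$. In all cases $n$ is finite, $n\equiv2\pmod4$, and
\begin{equation}\label{eq:second}
\psi_{n+2}=\tfrac14nk\,\psi_n.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $n>p+1$. Then $S_{p\pm1}(\lambda)=0$ for all $\lambda\neq\pm1$. For any $w$ we have $x^{p+1}=D_{p+1}(x,w)+wD_{p-1}(x,w)$. So $x^{p+1}$ sums to zero on each fibre $z\neq\pm2$ of $O$. On the fibre $z=2$, the map $(x,y)\mapsto(y,2y-x)$ translates $x$ by $r=y-x$, where $r^2=k-4\neq0$. Since $\sum_{j\in\F_p}(x+jr)^{p+1}=0$, the sum vanishes there too, and likewise for $z=-2$. Therefore
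\[0=\sum_Ox^{p+1}=c_{p+1}+c_{p-1}=2c_2\,\frac{\mu^{p/2}+\mu^{-p/2}}{\mu^{1/2}+\mu^{-1/2}}=2c_2\,k^{(p-1)/2},\]
where $c_{p\pm1}$ were read from $c_2\varphi^*$. So $c_2=0$ and $\psi=\varphi\neq0$.

Taking $\lambda^2=-1$ in \eqref{eq:res} gives $Q_M(k/4)=0$ whenever $4\mid M$ and $M<2n$, in the range where \eqref{eq:res} holds for $\psi$. The remaining claims follow from \eqref{eq:Q}.
\end{proof}

\subsection{Series of large order}

\begin{lemma}\label{lem:large}
We have $n\leq p+1$.
\end{lemma}

\begin{proof}
Otherwise $c_2=0$ and $\psi=\varphi$. By Lemma \ref{lem:series} and \eqref{eq:L},
\begin{equation}\label{eq:f}
f_M=Q_M(w)\,C_M\quad\text{for }0<M<2n,\qquad\text{where }C_M=\frac{\lambda^M+1}{\lambda^M-1}.
\end{equation}
Let $2pl$ be the least multiple of $2p$ with $2pl\geq n$. Then $2pl<2n$.

\emph{Assume that $l$ is not a power of $p$}, where $1$ counts as a power. With $t=X^2$ we can write
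\[\psi=t^{-pl}P(t)+O(t^{-pl-1}),\qquad P=\sum_{j<p}P_jt^j\neq0.\]
Then $Q_{2pl}=\sum_j\binom{2j}{j}P_jw^j$. For $j<p$, the binomial coefficient is nonzero in $\F$ exactly when $j\leq(p-1)/2$.

Choose $\lambda_0\neq\pm1$ with $\lambda_0^{2pl}=1$. There $C_{2pl}$ has a pole of order at least $p$. If $\lambda_0^2\neq-1$, then $w$ is a local coordinate at $\lambda_0$ and $f_{2pl}$ has at most a simple pole. If $\lambda_0^2=-1$, then $w-k/4$ has a double zero and $f_{2pl}$ is regular. In both cases $Q_{2pl}$ has a root of multiplicity greater than $(p-1)/2$. So $Q_{2pl}=0$, and $t^{(p+1)/2}$ divides $P$.

On the other hand, $Q_M(k/4)=0$ for all $M\leq2pl$ divisible by $4$. Up to that order, $\psi(\xi+k/4\xi)$ is thus odd under $\xi^2\mapsto-\xi^2$, which is the substitution $t\mapsto k-t$. Since $(k-t)^{-pl}=(-t)^{-pl}(1+O(t^{-p}))$, we get $P(k-t)=\pm P(t)$. As $k\neq0$, the polynomial $P$ has at least $p+1$ roots counted with multiplicity, a contradiction.

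\emph{Assume that $pl=p^a$.} Then $n>p^a$. Also $n\neq2p^a$, because $c_{2p^a}=c_2^{p^a}=0$ while $c_n=\psi_n\neq0$. Since $n\equiv2\pmod4$, we have $2p^a-2p<n\leq2p^a-4$, and $p\nmid n(n+2)$.

For even $M$ with $p^a<M<2p^a$, the prime $p$ divides $\binom{M}{M/2}$. Hence
\[N_M:=(\lambda-\lambda^{-1})\sum_O\frac{x^M}{Z-z}=\sum_{0\leq i<M/2}\binom Mi w^if_{M-2i}.\]
At $\lambda=1$, the left side has at most a simple pole and $w$ has a double pole. If $p\nmid M$, then $C_M$ has a simple pole with residue $2/M$. By \eqref{eq:f} and \eqref{eq:Q},
\[N_{n+2}=(\psi_{n+2}-n\psi_nw)C_{n+2}+(n+2)\psi_nwC_n.\]
The triple pole must cancel, so $n/(n+2)=(n+2)/n$ in $\F$. This means $n\equiv-1\pmod p$. Thus $n=2p^a-p-1$ and $n+4<2p^a$. We then have
\[N_{n+4}=\psi_{n+4}C_{n+4}+\psi_{n+2}w\,(3C_{n+2}-C_{n+4})+3\psi_nw^2(C_n+C_{n+2}).\]
The last term is regular at $\lambda=1$, because
\[C_n+C_{n+2}=\frac{2(\lambda^{2n+2}-1)}{(\lambda^n-1)(\lambda^{n+2}-1)}\]
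vanishes to order at least $p-2$. The triple pole gives $(3-\frac13)\psi_{n+2}=0$, which contradicts \eqref{eq:second}.
\end{proof}

\subsection{Galois action on twist parameters}

Let $\lambda\neq\pm1$, and choose $N$ prime to $p$ with $\lambda^N=\mu^N=1$. Let $K=\Q(e^{2\pi i/N})$. Fix a prime $\mathfrak p$ of $K$ above $p$ and an embedding of its residue field in $\F$. Let $u,v\in\frac1N\Z$ be such that $e^{2\pi iu}$ and $e^{2\pi iv}$ reduce to $\lambda^2$ and $\mu$. We write $\langle\cdot\rangle$ for the fractional part and $\|\cdot\|$ for the distance to $\Z$.

\begin{proposition}\label{prop:galois}
Let $M$ be even, with $0<M<2p-2$ and $M\neq p\pm1$. Assume that $S_M(\lambda)\neq0$ and $\lambda^2\neq\mu^{\pm1}$. Then $\|su\|>\|sv\|$ for all $s\in(\Z/N)^\times$, and $\lambda^2$ has order at most $5$.
\end{proposition}

\begin{proof}
The fibre of $O$ over $z=\lambda+\lambda^{-1}$ is nonempty, so $\lambda^2\neq-1$. Its points come from pairs with $A=\mathrm{diag}(\lambda,\lambda^{-1})$. They are determined by the diagonal entries $(a,b)$ of $B$, which satisfy $ab=w$, and $S_M(\lambda)=\sum(a^M+b^M)$. So if the fibre is stable under $(a,b)\mapsto(ha,h^{-1}b)$, then $h^M=1$. We produce such elements $h$ from $\mathrm{Gal}(\overline\Q/K)$.

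\emph{Covers of the nodal cubic.} We recall the following from \cite[\S2 and \S4]{Ch24}. Connected admissible $G_0$-covers of stable one-pointed curves of genus one form a smooth proper stack over $\Q$. Its geometric components correspond to the $\SL(\Z)$-orbits of generating pairs of $G_0$ up to conjugacy. The boundary points of a component are covers of the nodal curve $\PP^1/(0\sim\infty)$, marked at $1$. They are obtained from the pairs $(A,B)$ in the orbit by pinching the curve with monodromy $A$, and their nodes have stabilizers conjugate to $\langle A\rangle$.

An orbit thus has no zero coordinate exactly when no boundary point of its component has node stabilizers of order two. This property is Galois invariant.

Such a boundary point consists of two data. The first is a torsor over $\PP^1\setminus\{0,1,\infty\}$, with the monodromy of the torus cut along the pinched curve. The second is an isomorphism between its tangential fibres at $0$ and $\infty$, which intertwines the monodromies of the loop $t\mapsto e^{2\pi i}t$ and is defined up to their powers. Multiplying $B$ by $\mathrm{diag}(h,h^{-1})$ leaves the torsor unchanged, and multiplies the gluing by the same matrix.

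The pair of pants has boundary traces $z,z,k-2$. None of them is $\pm2$, and
\[z^2+z^2+(k-2)^2-z^2(k-2)-4=(k-4)(k-z^2)\neq0.\]
This is the compatibility condition of \cite{DLS22}. It says that the representation of the pair of pants is irreducible, hence determined by the three traces.

\emph{A model over $K$.} Consider the Kummer sheaf, with coefficients in the residue field of $\mathfrak p$, attached to the multivalued function
\[\eta^u(1-\eta)^v(1-t/\eta)^v.\]
Its monodromies at $\eta=0,t,1,\infty$ are nontrivial. Its first cohomology in the variable $\eta$ is therefore a local system $\mathcal V$ of rank two on $\PP^1\setminus\{0,1,\infty\}$, defined over $K$. This is the hypergeometric local system.

When $t$ tends to $0$, $1$ or $\infty$, the four-pointed line degenerates into two three-pointed lines. The monodromy around the node is $\lambda^{\pm2}$ or $\mu^{\pm2}$, which is nontrivial. So the node contributes nothing, and the tangential fibre of $\mathcal V$ is, Galois equivariantly, the direct sum of the one-dimensional cohomology groups of the two components. In the coordinates $\eta$ and $t/\eta$ at $t=0$, and $1/\eta$ and $\eta/t$ at $t=\infty$, the function becomes
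\[\begin{array}{lll}
t\to0:&\eta^{u}(1-\eta)^v,&t^{u}\,\eta^{-u}(1-\eta)^v,\\[2pt]
t\to\infty:\quad&t^{v}\,\eta^{-u}(1-\eta)^v,\quad&t^{u+v}\,\eta^{u}(1-\eta)^v.
\end{array}\]
At $t=1$ the two components carry the factors $1$ and $(1-t)^{2v}$.

The local eigenvalues of $\mathcal V$ at $0,1,\infty$ are thus $(1,\lambda^2)$, $(1,\mu^2)$ and $(\mu^{-1},\mu^{-1}\lambda^{-2})$, up to a simultaneous inversion. Scaling by $\lambda^{-1}$, $\mu^{-1}$ and $\lambda\mu$ gives the traces $z,k-2,z$. So, after extension of the structure group to $\PGL(\F)$, the projectivization of $\mathcal V$ is a model over $K$ of our torsor.

Let $j_\pm$ be the Galois character of the cohomology of $\eta^{\pm u}(1-\eta)^v$, and put $J=j_+/j_-$. The gluing matches the two lines in each column of the table. An element $\sigma\in\mathrm{Gal}(\overline\Q/K)$ acts on the fibre at $0$ by $(j_+,j_-)$, and on the fibre at $\infty$ by $(j_-,j_+)$. Conjugating the cover by $\sigma$ therefore multiplies the gluing by $\mathrm{diag}(J(\sigma)^{-1},J(\sigma))$. The resulting pair again defines a point of $O$. The ambiguity by signs and by powers of $A$ is harmless, since $O$ is $\Gamma$-invariant. We conclude that $J^M=1$.

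\emph{Jacobi sums.} The Frobenius values of $j_\pm$ are the reductions of Jacobi sums. By Weil \cite{We52}, the Jacobi sums with exponents $(u,v)$ define a Hecke character. Its value on $(\alpha)$, for $\alpha\equiv1\pmod{N^2}$, is
\[\prod_{s\in(\Z/N)^\times}\sigma_s^{-1}(\alpha)^{\langle su\rangle+\langle sv\rangle-\langle su+sv\rangle},\]
where $\sigma_s$ raises roots of unity to the power $s$. Other sign conventions only replace $J$ by $J^{-1}$. So the image of $J$ contains the reduction of $\prod_s\sigma_s^{-1}(\alpha)^{\epsilon(s)}$ for every such $\alpha$ prime to $p$, where
\[\epsilon(s)=2\langle su\rangle-\langle su+sv\rangle-\langle su-sv\rangle\in\{0,\pm1\}.\]
We have $\epsilon(s)=0$ exactly when $\|su\|>\|sv\|$.

Fix $s$, and let $p^f$ be the norm of $\mathfrak p$. Choose $\alpha$ congruent to $1$ at all primes above $p$ other than $\sigma_s\mathfrak p$, and such that $\sigma_s^{-1}(\alpha)$ reduces to a generator $\gamma$ of $\F_{p^f}^\times$. The product reduces to $\gamma$ raised to the power $\sum_{i=0}^{f-1}\epsilon(p^is)p^{f-i}$. Since $J^M=1$, the number
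\[\nu(s)=M\sum_{i\geq0}\epsilon(p^is)\,p^{-i-1}\]
is an integer. It satisfies $|\nu(s)|\leq M/(p-1)<2$ and $p\,\nu(s)-\nu(ps)=M\epsilon(s)$. As $M$ is even and different from $p\pm1$, this forces $\epsilon(s)=0$ for all $s$.

Thus $\{0,su\}$ and $\{sv,su+sv\}$ interlace in $\mathbb R/\Z$ for all $s$. By \cite[Theorem 4.8]{BH89}, the irreducible complex hypergeometric group with these parameters is finite. Its projective image is generated by two elements of the same order as $\lambda^2$. If that order exceeded $5$, they would be rotations in a cyclic or dihedral group, contradicting irreducibility.
\end{proof}

\subsection{Series of small order}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
By Lemmas \ref{lem:order} and \ref{lem:large}, we have $6\leq n\leq p+1$ and $n\equiv2\pmod4$. Call the pair $\{\lambda^2,\lambda^{-2}\}$ a \emph{class}, and say that it is \emph{active in weight $M$} if $S_M(\lambda)\neq0$. Distinct classes give distinct values of $w$, because $k\neq4$. By \eqref{eq:res}, \eqref{eq:Q} and \eqref{eq:second}, among the classes of order greater than $2$ that satisfy $\lambda^M=1$:
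\begin{itemize}
\item all are active for $M=n$ and for $M=n+2$;
\item at most two are inactive for $M=n+4$, since $Q_{n+4}$ has a nonzero linear term.
\end{itemize}
By Proposition \ref{prop:galois}, if $M<2p-2$ and $M\neq p\pm1$, the only class of order at least $6$ that can be active is $\{\mu,\mu^{-1}\}$.

If $n\geq14$ and $n\neq p-1$, take $M\in\{n,n+2\}$ different from $p\pm1$. There are at least two classes of order $M/2$, and both are active. If $n=p-1$, take $M=p+3$. Then $M/2\geq11$ is odd, so there are at least four classes of that order, and at least two are active. If $n=10$, the weights $12$ and $14$ show that $\mu$ has order both $6$ and $7$. Each case is contradictory.

So $n=6$, and we rescale the linear relations below so that $\psi_6=1$. Then $\psi_8=3k/2$. The class of order $4$ is active in weight $8$. So either $\mu$ has order $4$, or $\|sv\|<1/4$ for all $s$, which forces $\mu$ to have order $6$. That is, $k=2$ or $k=3$.

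Let $k=2$. The two classes of order $5$ are inactive in weight $10$, since $1/5<1/4$. They have $w=\pm1/\sqrt5$. But $Q_{10}=\psi_{10}-24w+21w^2$ cannot vanish at both values.

Let $k=3$. We use \eqref{eq:L}, with
\begin{align*}
\psi(XY-Z)&=\lambda^{-6}\xi^{-12}-6(w-1)Z\lambda^{-7}\xi^{-14}+O(\xi^{-16}),\\
Q_{12}&=\psi_{12}-10\psi_{10}w+162w^2-56w^3,\\
Q_{14}&=\psi_{14}-12\psi_{12}w+55\psi_{10}w^2-540w^3+126w^4.
\end{align*}
In weight $12$ with $\lambda^2=-1$, formula \eqref{eq:res} gives $Q_{12}(3/4)=1$. That is,
\[2\psi_{12}=15\psi_{10}-133.\]
The three classes of order $7$ are inactive in weight $14$. If $\lambda$ has order $7$, then $Z^3+Z^2-2Z-1=0$. This gives $7w^3-7w^2+1=0$ and $(w-1)Z=7w^2-5w$. So $Q_{14}-42w^2+30w$ vanishes at the three roots of this cubic. Modulo the cubic, it equals
\[(55\psi_{10}-456)w^2+12(1-\psi_{12})w+\text{constant}.\]
Hence $\psi_{12}=1$, so $\psi_{10}=9$, and $0=55\cdot9-456=39$ in $\F$. This is impossible for $p\geq17$.
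\end{proof}

\end{document}
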